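\documentclass[letterpaper,DIV=16]{scrartcl}
\usepackage{amssymb,amsthm,mathtools}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Spectral Gaps of Untruncated Haldane Pseudopotentials\\ on Cylinders and Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\minisec{Abstract}
We prove that the full Haldane pseudopotential for the Laughlin fraction $1/q$, $q$ odd, has a spectral gap on cylinders and long tori of every radius. The bound is uniform in the length and in the particle number. For $q=3$ we also deduce a gap on all wide cylinders and tori from the recently established planar gap. Together, these results determine the gap of the infinite cylinder at $\nu=1/3$, for all radii, up to an absolute constant. Finally, the truncated model of Nachtergaele, Warzel and Young is shown to be gapped for all values of its coupling constants.

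\tableofcontents

\section{Introduction}

The incompressibility of a fractional quantum Hall liquid is attributed to an energy gap above its ground states. The standard models in which to test this are Haldane's pseudopotentials \cite{Hal}. They are repulsive pair interactions in the lowest Landau level whose zero modes are Laughlin's wave function \cite{Lau} and its quasihole excitations. The gap conjecture states that their positive spectrum stays away from zero as the system grows.

We set the magnetic length to one and consider a cylinder of radius $1/\alpha$. Its lowest Landau level has an orthonormal basis of orbitals proportional to $e^{im\alpha y}e^{-(x-m\alpha)^2/2}$, $m\in\bZ$, with fermionic annihilation operators $c_m$. For an odd integer $q\geq3$, the pseudopotential for the filling $1/q$ is
\begin{equation}\label{eq:H}
H=\sum_{s\in\bZ/2}\ \sum_{j=1,3,\dots,q-2}B_{s,j}^*B_{s,j},\qquad
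B_{s,j}=\sum_{k\in s+\bZ,\ k>0}F_j(2k\alpha)\,c_{s+k}c_{s-k}.
\end{equation}
Here $F_j(t)=\mathrm{He}_j(t)e^{-t^2/4}$ with the Hermite polynomials $\mathrm{He}_j$, so that $F_1(t)=te^{-t^2/4}$.

For an interval $\Lambda\subseteq\bZ$, let $H_\Lambda$ be the compression of $H$ to the Fock space $\cF_\Lambda$ of the orbitals in $\Lambda$. Reading the orbital indices modulo $L$ and summing $s$ over one period gives the Hamiltonian $H_L^\per$ of the torus with sides $2\pi/\alpha$ and $\alpha L$. We set $H_\infty^\per:=H_\bZ$. For each of these operators, $\gap H$ is the largest $\gamma$ such that $H^2\geq\gamma H$ for all particle numbers. Equivalently, $\langle\psi,H\psi\rangle\geq\gamma\dist(\psi,\ker H)^2$.

Nachtergaele, Warzel and Young \cite{NWY} took $q=3$ and kept only the terms with $2k\leq3$. This leads to the finite-range model
\begin{equation}\label{eq:Htr}
H^{\rm tr}_{[a,b]}=\sum_{x=a}^{b-2}n_xn_{x+2}+\kappa\sum_{x=a}^{b-3}Q_x^*Q_x,\qquad n_x=c_x^*c_x,\quad Q_x=c_{x+1}c_{x+2}-\lambda\,c_xc_{x+3}.
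\end{equation}
Their main theorem is a gap for \eqref{eq:Htr}, uniform in the volume and the filling, for $\kappa>0$ and $|\lambda|$ up to about $5.3$. Warzel and Young \cite{WY} improved the periodic bound in the same range.

For the untruncated interaction with $q=3$, Shi and Xue \cite{SX} obtained a gap at filling $1/3$ on sufficiently thin tori by perturbation theory. On the sphere, the conjecture for $q=3$ was proved by OpenAI \cite{OAI} and by Scheer and Khalaf \cite{SK}, using computer-assisted certificates that exploit rotation symmetry. Gao \cite{Gao} raised the constant to $0.219$ on the sphere and in the plane. These results do not cover cylinders or tori of intermediate or large radius, nor any $q\geq5$.

\subsection{Main results}

The natural energy scale is the gap $g(\alpha)$ of $H_\bZ$ in the two-particle space. It is the smallest eigenvalue of the two Gram matrices of the vectors $(F_j(2k\alpha))_{k>0}$, one for integer and one for half-integer $k$. In particular $g(\alpha)>0$. For $q=3$ one has $g(\alpha)\sim4\alpha^2e^{-2\alpha^2}$ as $\alpha\to\infty$, and $g(\alpha)\sim\sqrt{\pi/8}\,/\alpha$ as $\alpha\to0$.

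Our main result needs neither a truncation nor a thin cylinder.

\begin{theorem}[Spectral gap at every radius]\label{thm:main}
For every odd $q\geq3$ and every $\alpha_0>0$ there are $c>0$ and $L_0<\infty$ such that, for all $\alpha\geq\alpha_0$, all finite or infinite intervals $\Lambda\subseteq\bZ$ and all $L\geq L_0$,
\begin{equation}
\gap H_\Lambda\geq c\,g(\alpha),\qquad \gap H_L^\per\geq c\,g(\alpha).
\end{equation}
\end{theorem}

The proof occupies Sections~\ref{sec:zero} and~\ref{sec:gap} and uses no numerical input. Since $\gap H_\bZ\leq g(\alpha)$, the bound is optimal up to the value of $c$. For finite $\Lambda$ the constant has to depend on $\alpha_0$: a pair occupying the two outermost orbitals is an eigenstate with positive energy $O(\alpha^2)$.

Without a boundary, this dependence can be removed for $q=3$.

\begin{theorem}[Uniformity in the radius]\label{thm:uniform}
Let $q=3$.
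\begin{enumerate}
\item There is $D_0$ such that $\gap\big(\alpha\sqrt{8/\pi}\,H_L^\per\big)\geq1/21$ whenever $\min\{2\pi/\alpha,\alpha L\}\geq D_0$. This includes $L=\infty$.
\item There are absolute constants $c>0$ and $L_0$ such that
\begin{equation}
\gap H_L^\per\geq c\,g(\alpha)
\end{equation}
for all $\alpha>0$ and all $L_0\leq L\leq\infty$ with $\alpha L\geq2\pi/\alpha$.
\end{enumerate}
\end{theorem}

The factor $\alpha\sqrt{8/\pi}$ gives the usual normalization, in which a pair of relative angular momentum one has unit energy in the plane. The condition $\alpha L\geq2\pi/\alpha$ only says that the circumference is the shorter side of the torus.

Theorem~\ref{thm:uniform} is proved in Section~\ref{sec:wide}. It uses the computer-assisted planar gap from the preprints \cite{OAI,Gao}, stated in \eqref{eq:Gao}, and it is our only result that does. Any positive planar gap suffices for part~2, and for part~1 with some positive number in place of $1/21$.

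Theorem~\ref{thm:main} and the description of the kernel in Lemma~\ref{lem:roots} give the following at once.

\begin{cor}[Incompressibility]
In the setting of Theorem~\ref{thm:main}, let $\Lambda$ be finite. The lowest $N$-particle energy of $H_\Lambda$ is zero if $N\leq\lceil|\Lambda|/q\rceil$, and at least $c\,g(\alpha)$ otherwise.
\end{cor}

The restriction on $\lambda$ in \cite[Theorem~1.1]{NWY} can be dropped as well, as we show in Section~\ref{sec:trunc}. The case $\lambda=0$ is diagonal and trivially gapped.

\begin{theorem}[Truncated model]\label{thm:trunc}
For all $\kappa>0$ and $\lambda\in\bC\setminus\{0\}$, with $M=\lceil8+5|\lambda|^2\rceil$,
\[
\inf_{|\Lambda|\geq4}\gap H^{\rm tr}_\Lambda\ \geq\ \frac14\min_{4\leq L\leq4M}\gap H^{\rm tr}_{[1,L]}\ >\ 0 .
\]
\end{theorem}

We do not compute the constants $c$, $L_0$ and $D_0$, and we do not treat bosons. For $q\geq5$ we make no claim about the limit $\alpha\to0$. For large $q$ the two-dimensional gap is in fact conjectured to close, see \cite{LNWY}.

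\subsection{Strategy and conventions}

The terms of \eqref{eq:H} have infinite range, so the usual methods for frustration-free chains \cite{FNW,Kna,Nac} do not apply directly. We embed the Fock space in a larger one, in which each particle also carries the label of a block of the cylinder. This is the localization in Fock space described in \cite{Lew}. In the larger space the zero modes are characterized by strictly local constraints.

For such constraints it suffices to bound one angle from below, however poorly. The bound comes from an explicit operator that glues zero modes across a cut. This operator is far from the identity on a thick cylinder, but it turns out to be boundedly invertible at every radius.

For a one-particle map $v$, let $\Gamma(v)$ be the map acting as $v^{\otimes N}$ on $N$ particles. For subspaces $X,Y$, let $\delta(X,Y)$ be the norm of the difference of their orthogonal projections. It is the largest distance of a unit vector in one subspace from the other. Hence
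\begin{equation}\label{eq:delta}
\delta(SX,SY)\leq\|S\|\|S^{-1}\|\,\delta(X,Y),\qquad
\delta(X,TX)\leq2\eps\quad\text{if }\|(T-1)|_X\|\leq\eps\leq\tfrac12 .
\end{equation}
In Sections~\ref{sec:zero} and~\ref{sec:gap} we assume $\alpha\geq\alpha_0$, and $\Lambda$ is finite unless stated otherwise. Constants depend only on $q$, $\alpha_0$ and any indicated parameters. We set
\[
p:=q-1,\qquad \eta:=\alpha_0^2/(2q).
\]

\section{Zero modes}\label{sec:zero}

\subsection{Roots and weights}

For $m=(m_1<\dots<m_N)$ write $|m\rangle=c_{m_1}^*\cdots c_{m_N}^*|\emptyset\rangle$, $\psi(m)=\langle m|\psi\rangle$ and $|m|^2=\sum_im_i^2$. We identify $|m\rangle$ with the Laurent polynomial $e^{-\alpha^2|m|^2/2}\cA z^m$, where $\cA$ is the signed sum over all permutations of $z_1,\dots,z_N$.

A \emph{root} is a configuration $r$ with $r_{i+1}-r_i\geq q$ for all $i$. Let $\psi_r$ be the vector corresponding to
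\begin{equation}\label{eq:Psi}
\Psi_r=\cA\Big[z^r\prod_{i<j}(1-z_i/z_j)^p\Big].
\end{equation}
The following description of $\cZ_\Lambda:=\ker H_\Lambda$ is well known; see \cite{RH,BH,SW}.

\begin{lem}[Root basis]\label{lem:roots}
The vectors $\psi_r$, with $r$ a root in $\Lambda$, form a basis of $\cZ_\Lambda$. If $\psi_r(m)\neq0$, then the sum of any $t$ entries of $m$ lies between the sums of the $t$ smallest and the $t$ largest entries of $r$. Every $\psi\in\cF_\Lambda$ agrees on all roots with some element of $\cZ_\Lambda$.
\end{lem}

\begin{proof}
Let $\Psi=\sum_m\Psi_mz^m$ correspond to $\psi$. The equations $B_{s,j}\psi=0$ are equivalent to $\sum_kk^j\Psi_{s-k,s+k,m_3,\dots}=0$ for all odd $j<q$. For even $j$ these sums vanish by antisymmetry. Thus $\psi\in\cZ_\Lambda$ if and only if $\Psi$ vanishes to order $q$ at $z_1=z_2$. This means that $\Psi=\Delta^pA$ with $\Delta=\prod_{i<j}(z_j-z_i)$ and an antisymmetric Laurent polynomial $A$.

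Now $\Psi_r=\Delta^p\cA z^n$, where $n_i=r_i-p(i-1)$ runs through all strictly increasing sequences. The highest and lowest powers of $z_1$ show that a combination of the $\Psi_r$ is supported in $\Lambda$ exactly when all its roots are. This proves the first claim.

The second claim holds for $\Delta$ and for $\cA z^n$, with $(0,\dots,N-1)$ and $n$ in place of $r$, and therefore for the product. Finally, $z^r$ is the product of the lexicographically leading monomials of the factors, so $\psi_r(r)\neq0$. The matrix $(\psi_r(r'))$ is thus triangular and invertible, which gives the third claim.
\end{proof}

For an interval $I\subseteq\bR$ define $\chi_I>0$ by
\begin{equation}
\chi_I(x)^2=\sqrt{\eta/\pi}\int_Ie^{-\eta(y-x)^2}\,dy .
\end{equation}
We also write $\chi_I$ for the multiplication operator on $\ell^2(\Lambda)$. The function $\chi_I^2$ is log-concave, being a convolution of log-concave functions. The function $e^{\eta x^2}\chi_I(x)^2$ is log-convex, being a Laplace transform. Therefore
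\begin{equation}\label{eq:phi}
\phi_I(x):=\tfrac12\alpha^2x^2+\log\chi_I(x)\qquad\text{satisfies}\qquad \alpha^2-\eta\leq\phi_I''\leq\alpha^2 .
\end{equation}
With $\Phi_I(m)=\sum_i\phi_I(m_i)$, the operator $\Gamma(\chi_I)$ maps the vector corresponding to $\cA z^m$ to $e^{\Phi_I(m)}|m\rangle$.

\subsection{Gluing zero modes}

A \emph{window} is a set $W\subseteq\Lambda$ of $q-1$ consecutive orbitals. It splits a root $r$ into three parts $r^-,r^0,r^+$, where $r^0=r\cap W$ has at most one element. Let $\cZ_\Lambda^W$ be the span of the vectors $\psi_{r^-}\wedge\psi_{r^0}\wedge\psi_{r^+}$ over all roots in $\Lambda$. Orbitals on opposite sides of $W$ are at least $q$ apart. Hence
\begin{equation}\label{eq:cut}
\cZ_\Lambda^W=\bigoplus_{\sigma\subseteq W,\ |\sigma|\leq1}\cZ_{\Lambda^-_\sigma}\wedge|\sigma\rangle\wedge\cZ_{\Lambda^+_\sigma},
\end{equation}
where $\Lambda_\sigma^-$ and $\Lambda_\sigma^+$ consist of the orbitals of $\Lambda$ to the left and to the right of $W$ that have distance at least $q$ from $\sigma$.

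\begin{theorem}[Gluing]\label{thm:glue}
There is a constant $K\geq1$ such that for every $\eps>0$ there are $\varrho$ and $\ell_0$ with the following property. For every $\Lambda$ and every window $W\subseteq\Lambda$ there is a number-conserving operator $S$, acting only on orbitals within distance $\varrho$ of $W$, with $\|S\|,\|S^{-1}\|\leq K$ and
\begin{equation}
\delta\big(\Gamma(\chi_I)\cZ_\Lambda,\ S\,\Gamma(\chi_I)\cZ_\Lambda^W\big)\leq\eps
\end{equation}
for every interval $I$ that contains the $\ell_0$-neighborhood of $W$.
\end{theorem}

It is essential that $K$ does not depend on $\eps$. The algebraic identity behind $S$ is a shuffle product in the sense of Feigin and Odesskii \cite{FO}. Other factorization properties of Laughlin states on a cylinder were used in \cite{JLS,SW}.

\begin{proof}
We first treat a single cut between two neighboring orbitals. We shift coordinates so that the cut is at $0$ and the orbitals are half-integers.

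\emph{1. The gluing operator.} A \emph{move} is a finitely supported matrix $d=(d_{uv})$, indexed by positive half-integers, with entries in $\{0,\dots,p\}$. Let $d_u$ and $d_v'$ be its row and column sums. Each nonzero row sends a particle from $-u$ to $-u+d_u$, and each nonzero column sends one from $v$ to $v-d_v'$. If $x_1,\dots,x_t$ are these sources and $y_1,\dots,y_t$ their targets, put
\[
O_d=c_{y_1}^*\cdots c_{y_t}^*c_{x_t}\cdots c_{x_1},\qquad
w_d^I=e^{\Phi_I(y)-\Phi_I(x)}\prod_{u,v}(-1)^{d_{uv}}\binom p{d_{uv}} .
\]
Also set $|d|=\sum d_{uv}$ and $E(d)=\sum d_{uv}(u+v)$.

Call $d$ \emph{admissible} if there are $u_0,v_0>0$ with $u_0+v_0=q$ such that, for all sets $U$ of nonzero rows and $U'$ of nonzero columns,
\begin{equation}\label{eq:adm}
\sum_{u\in U}u\geq|U|u_0+q\binom{|U|}2,\qquad \sum_{v\in U'}v\geq|U'|v_0+q\binom{|U'|}2 .
\end{equation}
Let $S^I=\sum_dw_d^IO_d$, summed over the admissible moves whose sources and targets lie in $\Lambda$. The move $d=0$ contributes the identity. We claim that if the cut splits a root $r$ in $\Lambda$ into $r^-$ and $r^+$, then
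\begin{equation}\label{eq:glue}
S^I\,\Gamma(\chi_I)(\psi_{r^-}\wedge\psi_{r^+})=\Gamma(\chi_I)\psi_r .
\end{equation}

Indeed, let $r^-$ have $n$ entries. The factor $\prod_{i\leq n<j}(1-z_i/z_j)^p$ in \eqref{eq:Psi} is symmetric in each of the two groups of variables. We may therefore antisymmetrize within the groups first and then expand this factor. This gives \eqref{eq:glue} with the sum over all moves. We can choose $u_0,v_0>0$ with $u_0+v_0=q$, $\max r^-\leq-u_0$ and $\min r^+\geq v_0$. By Lemma~\ref{lem:roots}, a move that violates \eqref{eq:adm} then annihilates $\Gamma(\chi_I)(\psi_{r^-}\wedge\psi_{r^+})$. Since $\psi_r\in\cF_\Lambda$, projecting onto $\cF_\Lambda$ removes the moves that leave $\Lambda$.

\emph{2. The coefficients are summable.} Let $d$ be admissible. Number its nonzero rows $i=1,2,\dots$ and its nonzero columns $j=1,2,\dots$ in order of decreasing sums. Summation by parts in \eqref{eq:adm} gives
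\[
E(d)\geq\sum_id_i\big(u_0+q(i-1)\big)+\sum_jd_j'\big(v_0+q(j-1)\big)=\frac q2\Big[\sum_id_i(2i-1)+\sum_jd_j'(2j-1)\Big].
\]
Moreover $d_i^2=\sum_jd_{ij}\big(d_{ij}+2\sum_{j'<j}d_{ij'}\big)\leq p\sum_jd_{ij}(2j-1)$, and likewise for the columns. Thus
\[
\sum_id_i^2+\sum_j(d_j')^2\leq\frac{2p}q\,E(d).
\]
Expand $\phi_I$ to second order around each source and use \eqref{eq:phi}. The terms proportional to $\phi_I'(0)$ cancel, and
\[
\Phi_I(y)-\Phi_I(x)\leq-(\alpha^2-\eta)E(d)+\alpha^2\frac pq\,E(d)\leq-\eta E(d).
\]
Hence $|w_d^I|\leq\omega_d:=\prod_{u,v}\binom p{d_{uv}}e^{-\eta d_{uv}(u+v)}$. For every $\tau\geq0$,
\begin{equation}\label{eq:sum}
\sum_d\omega_d\,e^{2\tau|d|}=\prod_{n\geq1}\big(1+e^{2\tau-\eta n}\big)^{pn}<\infty .
\end{equation}
Since $\|O_d\|\leq1$, the series for $S^I$ converges in norm, uniformly in $\Lambda$, $I$ and $\alpha$.

\emph{3. Every move draws particles toward the cut.} We show that
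\begin{equation}\label{eq:toward}
\sum_l|y_l|\leq\sum_l|x_l|-1\qquad\text{for admissible }d\neq0 .
\end{equation}
Let $U$ and $U'$ be the rows and columns whose particles cross the cut. Then
\[
\sum_l|y_l|-\sum_l|x_l|=-2|d|+2\sum_{u\in U}(d_u-u)+2\sum_{v\in U'}(d_v'-v).
\]
This is an integer, and it is negative if $U=U'=\emptyset$. Otherwise assume, by symmetry, that $e:=|U|-|U'|\geq0$. By \eqref{eq:adm},
\[
\sum_Uu+\sum_{U'}v\ \geq\ q|U||U'|+eu_0+q\binom e2\ >\ p|U||U'| .
\]
Since $\sum_Ud_u+\sum_{U'}d_v'\leq|d|+p|U||U'|$, this proves \eqref{eq:toward}.

\emph{4. Invertibility.} Say that a move has range $R$ if all its sources and targets lie in $[-R,R]$. Let $G=\sum_m\max\{R-|m|,0\}\,c_m^*c_m$. By \eqref{eq:toward}, a nonzero admissible move of range $R$ raises $G$ by at least one. An arbitrary move changes $G$ by at most $2|d|$. Therefore
\[
\big\|e^{-\tau G}(S^I-1)e^{\tau G}\big\|\leq e^{-\tau}\sum_d\omega_d+\sum_{d\text{ not of range }R}\omega_d\,e^{2\tau|d|}.
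\]
By \eqref{eq:sum} we can choose first $\tau$ and then $R$ so that both terms are at most $1/4$. Then $\|(S^I)^{-1}\|\leq2e^{\tau\|G\|}$, and $\|G\|\leq R(2R+1)$. The same estimates hold for the partial sum $S_\varrho^I$ over the moves of range $\varrho$. So $S^I$, $S_\varrho^I$ and their inverses are bounded by a constant $K_1$ that does not depend on $\varrho$.

\emph{5. Conclusion.} By Step~2, $\|S^I-S_\varrho^I\|\to0$ uniformly as $\varrho\to\infty$. For fixed $\varrho$ and $I\supseteq[-\ell_0,\ell_0]$, the ratios $w_d^I/w_d^\bR=\prod_l\chi_I(y_l)/\chi_I(x_l)$ tend to one as $\ell_0\to\infty$. Thus $S^I$ is uniformly as close as we wish to the local operator $S_\varrho^\bR$.

Apply this twice. First use the cut at the left end of $W$, in the interval $\Lambda\cap(-\infty,\max W]$. Then use the cut at the right end of $W$, in $\Lambda$. By \eqref{eq:glue}, the product of the two operators $S^I$ maps $\Gamma(\chi_I)\cZ_\Lambda^W$ onto $\Gamma(\chi_I)\cZ_\Lambda$. Let $S$ be the product of the two operators $S_\varrho^\bR$. The theorem follows from \eqref{eq:delta}, with $K=K_1^2$.
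\end{proof}

\subsection{A gap for a fixed number of particles}

\begin{lem}[Few particles]\label{lem:few}
For every $N$ there is $C_N$ such that, for all $\Lambda$, all intervals $I\subseteq\bR$ and all $N$-particle vectors $\psi\in\cF_\Lambda$,
\begin{equation}\label{eq:few}
\dist\big(\Gamma(\chi_I)\psi,\Gamma(\chi_I)\cZ_\Lambda\big)^2\leq\frac{C_N}{g(\alpha)}\sum_{s,j}\chi_I(s)^4\,\|\Gamma(\chi_I)B_{s,j}\psi\|^2 .
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:roots} we may subtract a zero mode and assume that $\psi$ vanishes on all roots. We bound the norm of $\xi=\Gamma(\chi_I)\psi$.

In each configuration $m$ that is not a root, choose a pair $s\pm k_0$ with $0<k_0<q/2$. The set $s+\bZ$ has $p/2$ points in $(0,q/2)$. So there is an odd polynomial $f$ of degree less than $q$ that equals one at $k_0$ and vanishes at the other such points. Only finitely many $f$ occur. Consider
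\[
B=\sum_{k\geq k_0}f(k)e^{-\alpha^2(k^2-k_0^2)}c_{s+k}c_{s-k}.
\]
Its coefficients are bounded in $\ell^2$, uniformly in $\alpha\geq\alpha_0$. By the definition of $g(\alpha)$, we have $B=\sum_ja_jB_{s,j}$ with $\sum_j|a_j|^2\leq C/g(\alpha)$.

Let $m^k$ arise from $m$ by replacing $s\pm k_0$ with $s\pm k$. Evaluating $B\psi$ at $m\setminus\{s\pm k_0\}$ gives
\[
\xi(m)=\xi_0(m)+\sum_{k>k_0}\pm f(k)\,e^{\Phi_I(m)-\Phi_I(m^k)}\,\xi(m^k),
\]
where terms with a repeated orbital or an orbital outside $\Lambda$ are absent, and
\[
|\xi_0(m)|=\chi_I(s-k_0)\chi_I(s+k_0)\,\big|(\Gamma(\chi_I)B\psi)(m\setminus\{s\pm k_0\})\big| .
\]
We write this as $\xi=\xi_0+T\xi$, where $\xi_0$ and the rows of $T$ vanish on roots. Log-concavity gives $\chi_I(s-k_0)\chi_I(s+k_0)\leq\chi_I(s)^2$. Hence $\|\xi_0\|^2$ is bounded by an expression of the form on the right side of \eqref{eq:few}. It remains to bound $\sum_n\|T^n\|$.

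Since $\phi_I''\geq4\eta$ and $|m^k|^2-|m|^2=2(k^2-k_0^2)$,
\[
|T(m,m^k)|\leq T_0(m,m^k)\,e^{-\eta(|m^k|^2-|m|^2)},\qquad T_0(m,m^k):=|f(k)|\,e^{-2\eta(k^2-k_0^2)} .
\]
The row sums of $T_0$ are bounded, and each column has at most $qN^2$ nonzero entries. So $\|T_0\|\leq C_N'$.

Suppose that $n$ successive replacements lead from $m$ to $m'$, both in increasing order, and put $h=m'-m$. Spreading a pair preserves the total sum, lowers none of the tail sums $\sum_{i\geq l}m_i$, and raises at least one of them. Thus the numbers $t_l=\sum_{i\geq l}h_i$ satisfy $t_1=0$, $t_l\geq0$ and $n\leq\sum_lt_l\leq N^{3/2}|h|$. Also $\langle m,h\rangle=\sum_{l\geq2}(m_l-m_{l-1})t_l\geq0$. Hence $|m'|^2-|m|^2\geq|h|^2\geq n^2/N^3$. This gives $\|T^n\|\leq(C_N')^ne^{-\eta n^2/N^3}$, which is summable.
\end{proof}

\section{Proof of the spectral gap}\label{sec:gap}

We first recall a gap criterion and construct the chain to which it will be applied. The key estimate is Lemma~\ref{lem:angle}. We deduce the open case of Theorem~\ref{thm:main} from it, then prove it, and finally treat the torus.

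\subsection{An angle criterion}

Let $P_J$ be orthogonal projections, indexed by finite intervals of integers, such that
\begin{equation}\label{eq:local}
P_J\leq P_{J'}\quad\text{if }J'\subseteq J,\qquad [P_J,P_{J'}]=0\quad\text{if }J\cap J'=\emptyset .
\end{equation}
Part~1 of the next lemma is the analogue of the submultiplicativity of maximal correlations for Markov chains, see \cite{Bra}. Part~2 is the argument of Fannes, Nachtergaele and Werner \cite{FNW}.

\begin{lem}[Angle criterion]\label{lem:crit}\hfill
\begin{enumerate}
\item If $\|P_{[a,b]}P_{[b,c]}-P_{[a,c]}\|\leq\theta$ for all $a\leq b\leq c$, then $\|P_JP_{J'}-P_{J\cup J'}\|\leq\theta^{|J\cap J'|}$ for all overlapping $J,J'$.
\item Suppose that $\|P_JP_{J'}-P_{J\cup J'}\|\leq1/4$ whenever $|J\cap J'|\geq M$. Divide an interval $J$ into $n\geq2$ segments of at least $M$ sites each, and let $A_l$ be the union of segments $l$ and $l+1$. Then $h=\sum_l(1-P_{A_l})$ satisfies $h^2\geq h/2$ and $1-P_J\leq2h$.
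\end{enumerate}
\end{lem}

\begin{proof}
1. We may assume that $J=[a,b']$ and $J'=[b,c]$ with $a\leq b\leq b'\leq c$. Let $x\in\ran P_{[b,c]}$ be orthogonal to $\ran P_{[a,c]}$. Then $x_1=P_{[a,b]}x$ has norm at most $\theta\|x\|$. By \eqref{eq:local}, $x_1$ lies in $\ran P_{[b+1,c]}$ and is again orthogonal to $\ran P_{[a,c]}$. Repeating this step with $b+1,\dots,b'$ gives $\|P_{[a,b']}x\|\leq\theta^{b'-b+1}\|x\|$.

2. The hypothesis implies that $\ran P_J\cap\ran P_{J'}=\ran P_{J\cup J'}$ when $|J\cap J'|\geq M$. Hence $\ker h=\ran P_J$. Put $h_l=1-P_{A_l}$. The two-projection inequality \cite[Lemma~6.3]{FNW} states that $EF+FE\geq-\|E^\perp F^\perp-E^\perp\wedge F^\perp\|(E+F)$. It gives $h_lh_{l+1}+h_{l+1}h_l\geq-\frac14(h_l+h_{l+1})$. All other pairs commute and have nonnegative products. Thus $h^2\geq h/2$.
\end{proof}

\subsection{An auxiliary chain}

Partition $\bR$ into consecutive intervals $I_i$, called \emph{blocks}. For an interval $J$ of indices, let $\chi_J$ be the weight of $\bigcup_{i\in J}I_i$, so that $\chi_J^2=\sum_{i\in J}\chi_i^2$. Introduce fermionic modes $e_{m,i}$ with annihilation operators $c_{m,i}$, one for each orbital $m\in\Lambda$ and each block $i$. Define
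\[
v_Je_m=\sum_{i\in J}\chi_i(m)\,e_{m,i},\qquad V_J=\Gamma(v_J)=\iota_J\,\Gamma(\chi_J),
\]
where $\iota_J=\Gamma(v_J\chi_J^{-1})$ is an isometry. The orthogonal projection onto $V_J\cZ_\Lambda$ is an even operator on the modes $\Lambda\times J$. We extend it by the identity on the other modes and call it $P_J$. Its range is denoted by $\cK_J$.

For $i\in J$ we have $c_{m,i}V_J=\chi_i(m)V_Jc_m$. For $J'\subseteq J$, expanding in the occupation basis of the modes $\Lambda\times(J\setminus J')$ therefore gives
\begin{equation}\label{eq:expand}
V_J\psi=\sum_\tau c_{m_1,i_1}^*\cdots c_{m_t,i_t}^*\,V_{J'}\psi_\tau,\qquad
\psi_\tau=\Big(\prod_l\chi_{i_l}(m_l)\Big)c_{m_t}\cdots c_{m_1}\psi .
\end{equation}
Here $\tau=\{(m_1,i_1),\dots,(m_t,i_t)\}$ runs through the subsets of these modes. Each $c_m$ commutes with all $B_{s,j}$, so it preserves $\cZ_\Lambda$. Hence $\cK_J\subseteq\cK_{J'}$. Even operators on disjoint sets of modes commute, so \eqref{eq:local} holds.

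We will use one estimate on the weights. Suppose that $I_b$ is bounded, with length at least $\ell\geq2q+2$ and midpoint $x_b$. Then
\begin{equation}\label{eq:ratio}
\sum_{m\leq x_b+q}\ \sum_{i>b}\frac{\chi_i(m)^2}{\chi_b(m)^2}+\sum_{m\geq x_b-q}\ \sum_{i<b}\frac{\chi_i(m)^2}{\chi_b(m)^2}\leq\eps_\ell,\qquad \lim_{\ell\to\infty}\eps_\ell=0 .
\end{equation}
To see this, let $y=m-x_b\leq q$. The Gaussian tail bound gives $\sum_{i>b}\chi_i(m)^2\leq e^{-\eta(\ell/2-y)^2}$. Integrating over $x_b+[q,q+1]$ gives $\chi_b(m)^2\geq\sqrt{\eta/\pi}\,e^{-\eta(q+1-y)^2}$. The ratios form a geometric series whose sum tends to zero with $1/\ell$. The second sum is symmetric.

\begin{lem}[Angle bound]\label{lem:angle}
There are constants $\theta<1$ and $\ell$, with $\eps_\ell\leq1$, such that
\[
\|P_{[a,b]}P_{[b,c]}-P_{[a,c]}\|\leq\theta
\]
whenever $a\leq b\leq c$, the block $I_b$ is bounded and of length at least $\ell$, and $I_b\cap\bZ\subseteq\Lambda$.
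\end{lem}

\subsection{The gap for open boundary conditions}\label{sec:obc}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $H_\Lambda$, given Lemma~\ref{lem:angle}]
It suffices to consider finite $\Lambda$. Indeed, $H$ is bounded on each $N$-particle space, so the inequality $H_\Lambda^2\geq cg(\alpha)H_\Lambda$ passes to strong limits.

Fix $M\geq2$ with $\theta^M\leq1/4$. If $|\Lambda|<2M\ell$, the particle number is bounded, and Lemma~\ref{lem:few} with $I=\bR$ gives the claim. Otherwise let $n=\lfloor|\Lambda|/(M\ell)\rfloor$. Divide $[\min\Lambda-\frac12,\max\Lambda+\frac12]$ into $nM$ blocks of equal length, which lies in $[\ell,2\ell]$. Extend the first and the last block to half-lines.

The bound of Lemma~\ref{lem:angle} is trivial if $a=b$ or $b=c$, so it holds for all $a\leq b\leq c$. Thus Lemma~\ref{lem:crit} applies, with $n$ segments of $M$ blocks. The map $V=V_{[1,nM]}$ is an isometry, since $\chi_\bR=1$. For a vector $\psi$ with a fixed particle number and $x=V\psi$, we obtain
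\begin{equation}\label{eq:first}
\dist(\psi,\cZ_\Lambda)^2=\|(1-P_{[1,nM]})x\|^2\leq2\langle x,hx\rangle .
\end{equation}
It remains to show that
\begin{equation}\label{eq:compare}
\langle x,hx\rangle\leq\frac C{g(\alpha)}\langle\psi,H_\Lambda\psi\rangle .
\end{equation}

Let $A=A_l$, and let $N_A$ be the number of particles in the modes $\Lambda\times A$. It commutes with $P_A$. We split $(1-P_A)x$ according to whether $N_A\leq N_0$, with $N_0$ chosen below.

For the first part, use \eqref{eq:expand} with $J'=A$, and apply Lemma~\ref{lem:few} to each $\psi_\tau$ that has at most $N_0$ particles. Since $B_{s,j}\psi_\tau=(B_{s,j}\psi)_\tau$, we have $\sum_\tau\|V_AB_{s,j}\psi_\tau\|^2=\|B_{s,j}\psi\|^2$. Hence
\begin{equation}\label{eq:low}
\big\|\mathbf 1_{N_A\leq N_0}(1-P_A)x\big\|^2\leq\frac{C(N_0)}{g(\alpha)}\sum_{s,j}\chi_A(s)^4\|B_{s,j}\psi\|^2 .
\end{equation}

For the second part, let $A^+$ be the union of those of $A_{l-1},A_l,A_{l+1}$ that exist, and put $y=(1-P_{A^+})x$. Then $(1-P_A)x=(1-P_A)y$. Both $x$ and $P_{A^+}x$ belong to the product of $\ran\iota_{A^+}$ with the Fock space of the remaining modes. So does $y$, and therefore
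\[
\langle y,N_Ay\rangle\leq\sum_{m\in\Lambda}\frac{\chi_A(m)^2}{\chi_{A^+}(m)^2}\,\|y\|^2\leq C_0\|y\|^2,\qquad C_0:=8M\ell+3 .
\]
In the last step, each orbital lying in a block of $A^+$ contributes at most one. The other orbitals are covered by \eqref{eq:ratio}, applied to the blocks adjacent to $A$. Markov's inequality and Lemma~\ref{lem:crit} for the interval $A^+$ now give
\begin{equation}\label{eq:high}
\big\|\mathbf 1_{N_A>N_0}(1-P_A)x\big\|^2\leq\frac{C_0}{N_0}\|y\|^2\leq\frac{2C_0}{N_0}\sum_{|l'-l|\leq1}\|(1-P_{A_{l'}})x\|^2 .
\end{equation}

Sum \eqref{eq:low} and \eqref{eq:high} over $l$, and use $\sum_l\chi_{A_l}(s)^4\leq2$. The result is
\[
\langle x,hx\rangle\leq\frac{2C(N_0)}{g(\alpha)}\langle\psi,H_\Lambda\psi\rangle+\frac{6C_0}{N_0}\langle x,hx\rangle .
\]
Choosing $N_0=\lceil12C_0\rceil$ proves \eqref{eq:compare}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:angle}}

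We show that, up to small errors, one bounded similarity turns the three subspaces into subspaces with commuting projections.

\begin{proof}[Proof of Lemma~\ref{lem:angle}]
Let $J$ be any of $[a,b]$, $[b,c]$ and $[a,c]$, and choose a window $W\subseteq[x_b-q,x_b+q]$. Given $\eps>0$, take $S$ from Theorem~\ref{thm:glue}. For large $\ell$, all three unions of blocks contain the $\ell_0$-neighborhood of $W$. Thus
\begin{equation}\label{eq:a1}
\delta\big(V_J\cZ_\Lambda,\ \iota_JS\,\Gamma(\chi_J)\cZ_\Lambda^W\big)\leq\eps .
\end{equation}

Let $\widetilde S$ be the copy of $S$ that acts on the modes $(m,b)$. Let $\iota_J'$ arise from $\iota_J$ by replacing the unit vector $v_Je_m/\chi_J(m)$ with $e_{m,b}$, for each of the at most $2\varrho+q$ orbitals on which $S$ acts. Then $\iota_J'S=\widetilde S\iota_J'$. Replacing one orbital at a time gives $\|\iota_J-\iota_J'\|\leq\sum_m\sqrt{2-2\chi_b(m)}$, summed over these orbitals. Hence
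\begin{equation}\label{eq:a2}
\|\iota_JS-\widetilde S\iota_J\|\leq\eps\qquad\text{for large }\ell .
\end{equation}

Next let $\Theta$ be the projection onto the states in which the following modes are empty: all $(m,i)$ with $i>b$ and $m\leq\max W$, and all $(m,i)$ with $i<b$ and $m\geq\min W$. For $i\in J$ we have $\|c_{m,i}V_J\psi\|\leq(\chi_i(m)/\chi_b(m))\|V_J\psi\|$. So \eqref{eq:ratio} yields
\begin{equation}\label{eq:a3}
\|(1-\Theta)V_J\psi\|^2\leq\eps_\ell\|V_J\psi\|^2 .
\end{equation}
Define $P_J^\flat$ and $\cK_J^\flat$ like $P_J$ and $\cK_J$, with $\Theta V_J\cZ_\Lambda^W$ in place of $V_J\cZ_\Lambda$. Recall that $K$ does not depend on $\eps$. By \eqref{eq:delta} and \eqref{eq:a1}--\eqref{eq:a3}, we can choose first $\eps$ and then $\ell$ so that
\begin{equation}\label{eq:a4}
\delta\big(\cK_J,\widetilde S\cK_J^\flat\big)\leq\frac1{6K^2}\qquad\text{for all three }J .
\end{equation}

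We claim that
\begin{equation}\label{eq:flat}
P_{[a,b]}^\flat P_{[b,c]}^\flat=P_{[a,c]}^\flat .
\end{equation}
By \eqref{eq:cut}, $P_J^\flat=\sum_\sigma P_{J,\sigma}^-P_{J,\sigma}^0P_{J,\sigma}^+$. The three factors are even projections. They act on the modes whose orbital lies to the left of $W$, in $W$, and to the right of $W$, respectively.

The middle factor prescribes the configuration $\sigma$ in block $b$ and the vacuum in the other blocks of $J$. So the middle factors are orthogonal for different $\sigma$, and they satisfy \eqref{eq:flat} for equal $\sigma$.

For the left factors, let $R_{J'}$ be the projection $P_{J'}$ formed with $\cZ_{\Lambda_\sigma^-}$ in place of $\cZ_\Lambda$, acting on the modes to the left of $W$. Let $R_0$ project these modes onto the vacuum in the blocks $b+1,\dots,c$. Then
\[
P_{[a,b],\sigma}^-=R_{[a,b]},\qquad P_{[b,c],\sigma}^-=R_{\{b\}}R_0,\qquad P_{[a,c],\sigma}^-=R_{[a,b]}R_0 .
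\]
Since $R_{[a,b]}\leq R_{\{b\}}$ by \eqref{eq:expand}, the left factors satisfy \eqref{eq:flat}. The right factors are symmetric, which proves the claim.

By \eqref{eq:flat}, the distance of a vector from $\cK_{[a,c]}^\flat$ is at most the sum of its distances from $\cK_{[a,b]}^\flat$ and $\cK_{[b,c]}^\flat$. Applying $\widetilde S$, we get for every $x$
\[
\dist\big(x,\widetilde S\cK_{[a,c]}^\flat\big)\leq K^2\Big[\dist\big(x,\widetilde S\cK_{[a,b]}^\flat\big)+\dist\big(x,\widetilde S\cK_{[b,c]}^\flat\big)\Big].
\]
Let $x\in\cK_{[b,c]}$ be a unit vector orthogonal to $\cK_{[a,c]}$. By \eqref{eq:a4}, we have $\frac56\leq K^2\dist(x,\cK_{[a,b]})+\frac13$. Hence $\|P_{[a,b]}x\|^2\leq1-1/(4K^4)=:\theta^2$.
\end{proof}

\subsection{The gap for periodic boundary conditions}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $H_L^\per$]
Let $L\geq L_0:=5M\ell$ and $n=\lfloor L/(M\ell)\rfloor$. Partition $\bR$ into blocks of length $L/(nM)$. As auxiliary modes take the pairs $(m,i)\in\bZ^2$ modulo $(L,nM)$. The blocks now form a ring, and the modes of a proper arc $J$ are labeled by $\bZ\times J$.

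Define $P_J$ using the closure of $\bigcup_\Lambda V_J\cZ_\Lambda$, the union being over finite $\Lambda$. By translation invariance this does not depend on the lift of the arc. It is the strong limit of the earlier projections as $\Lambda\uparrow\bZ$. Therefore \eqref{eq:local} and Lemma~\ref{lem:angle} hold for proper arcs. Form $n\geq5$ segments and the arcs $A_1,\dots,A_n$ cyclically. The proof of Lemma~\ref{lem:crit} gives $h^2\geq h/2$ for $h=\sum_l(1-P_{A_l})$.

The map $ve_m=\sum_{i\in\bZ}\chi_i(m)e_{m,i}$ is an isometry on $\ell^2(\bZ/L\bZ)$. Put $V=\Gamma(v)$. We claim that $\ker h\subseteq V\ker H_L^\per$. Let $x\in\ker h$. Any two adjacent blocks lie in some $A_l$, so $x$ is annihilated by all operators $\chi_{i+1}(m)c_{m,i}-\chi_i(m)c_{m,i+1}$. The corresponding one-particle vectors span a dense subspace of $(\ran v)^\perp$. Hence $x=V\psi_0$ for some $\psi_0$. By \eqref{eq:phi}, the series
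\[
B_{s,j}^{(i)}=\sum_{k>0}\frac{F_j(2k\alpha)}{\chi_i(s+k)\chi_i(s-k)}\,c_{s+k,i}\,c_{s-k,i}
\]
converges in norm. It annihilates $\cK_J$ for $i\in J$, and $B_{s,j}^{(i)}V=VB_{s,j}$. Thus $B_{s,j}\psi_0=0$ for all $s$ and $j$, as claimed. Consequently
\[
\dist(\psi,\ker H_L^\per)^2\leq\dist(V\psi,\ker h)^2\leq2\langle V\psi,hV\psi\rangle ,
\]
which replaces \eqref{eq:first}.

The expansion \eqref{eq:expand} holds for $V\psi$ and a proper arc $J'$, if each $\psi_\tau$ is read as an $L$-periodic antisymmetric function on $\bZ^N$. This lift commutes with the $B_{s,j}$. For bounded $I$, inequality \eqref{eq:few} extends to bounded functions, by restricting them to $\Lambda\uparrow\bZ$ and using dominated convergence. Hence \eqref{eq:low} holds with $s$ summed over $\bZ/2$. The proof of \eqref{eq:high} is unchanged. Since $\sum_{l=1}^n\sum_{t\in\bZ}\chi_{A_l}(s+tL)^4\leq2$, we obtain \eqref{eq:compare} for $H_L^\per$.
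\end{proof}

\section{Wide cylinders and tori}\label{sec:wide}

In this section $q=3$.

\subsection{The planar model and its periodization}

Realize the planar lowest Landau level as $L^2(\bR)$, with Hermite functions $e_n$ and the operator $\mathbf ne_n=ne_n$. For $z=(x+iy)/\sqrt2$, the magnetic translations are $(U_zf)(X)=e^{iy(X-x/2)}f(X-x)$. Let $c(f)$ be the annihilation operator of $f$, and put
\[
c_j(z)=c(U_ze_j),\qquad b(z)=c_1(z)c_0(z),\qquad \beta_z=b(z)^*|\emptyset\rangle,\qquad d\mu=dx\,dy/\pi .
\]
The vectors $\beta_z$ are coherent states of the center of mass, and $\int|\beta_z\rangle\langle\beta_z|\,d\mu$ is the projection $P^{(1)}$ onto relative angular momentum one. The planar pseudopotential is thus $H^{\rm pl}=\sum_{i<j}P_{ij}^{(1)}=\int b(z)^*b(z)\,d\mu(z)$. Gao \cite[Corollary~1.3]{Gao}, improving the constant of \cite{OAI}, proved that
\begin{equation}\label{eq:Gao}
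(H^{\rm pl})^2\geq0.219\,H^{\rm pl}\qquad\text{for every particle number.}
\end{equation}

For a Schwartz function $f$ let $(\Pi f)(m)=\sqrt\alpha\sum_{l\in\bZ}f(\alpha(m+lL))$, and let $\Omega=(\alpha L\bZ+2\pi i\bZ/\alpha)/\sqrt2$. For $L=\infty$, keep only $l=0$ and the second period. We have $\Pi U_\omega=\pm\Pi$ for $\omega\in\Omega$, and Poisson summation gives
\begin{equation}\label{eq:Poisson}
\langle\Pi f,\Pi f'\rangle=\langle f,f'\rangle+\sum_{\omega\in\Omega\setminus\{0\}}\pm\langle f,U_\omega f'\rangle .
\end{equation}
A hat on a normal-ordered expression means that each $c(f)$ is replaced by $c(\Pi f)$, while scalar coefficients are kept. Inserting $e_0$ and $e_1$ gives
\[
\hat b(z)=\alpha\sqrt{2/\pi}\sum_{s\in\bZ/2}e^{-iy(2\alpha s-x)}e^{-(\alpha s-x)^2}B_{s,1}.
\]
Integrating first over $y$ and then over $x$, we find
\begin{equation}
\hat H:=\int_{\bC/\Omega}\hat b(z)^*\hat b(z)\,d\mu(z)=\alpha\sqrt{8/\pi}\;H_L^\per .
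\end{equation}

\begin{theorem}[Transfer from the plane]\label{thm:transfer}
Suppose that $(H^{\rm pl})^2\geq\gamma H^{\rm pl}$ for all particle numbers, with $\gamma>0$. Let $\gamma'\in(0,1)$ satisfy
\begin{equation}\label{eq:cond}
\int_0^1\frac{u\,du}{1-(1-\gamma')u}>\frac1{2\gamma}.
\end{equation}
Then $\hat H^2\geq\gamma'\hat H$ for all particle numbers whenever $D:=\min\{2\pi/\alpha,\alpha L\}$ is sufficiently large.
\end{theorem}

The integral diverges as $\gamma'\to0$, so every $\gamma>0$ yields some $\gamma'>0$.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}, given Theorem~\ref{thm:transfer}]
For $\gamma'=1/21$, the integral in \eqref{eq:cond} equals $(21/20)^2(\log21-20/21)>2.30$. Since $1/(2\cdot0.219)<2.29$, part~1 follows from \eqref{eq:Gao}. For part~2 put $\alpha_0=2\pi/D_0$. If $\alpha\geq\alpha_0$, apply Theorem~\ref{thm:main}. If $\alpha<\alpha_0$, then both sides of the torus exceed $D_0$ and $g(\alpha)\leq C/\alpha$, so part~1 applies.
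\end{proof}

\subsection{Proof of Theorem~\ref{thm:transfer}}

We average a localized inequality over translations, in the spirit of the finite-size criteria of Knabe \cite{Kna} and of Gosset and Mozgunov \cite{GM}. As in \cite{OAI}, we work with the normal-ordered square of the Hamiltonian. The localization is by the operator $t^{\mathbf n}$, which maps each $\beta_z$ to a multiple of $\beta_{tz}$. For this reason every error term is bounded by a multiple of $\hat H$.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
We write $O(\eps)\hat H$ for a quadratic form whose modulus is at most $C\eps\hat H$, with $C$ independent of the geometry and the particle number. Similarly, $o_D(1)$ denotes a quantity that tends to zero as $D\to\infty$ with all other parameters fixed. If $\|E(z,w)\|\leq e(w)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\Big|\int_{\bC/\Omega}\int_\bC\big\langle\hat b(z)\psi,E(z,w)\hat b(z+w)\psi\big\rangle\,d\mu(w)\,d\mu(z)\Big|\leq\langle\psi,\hat H\psi\rangle\int e\,d\mu .
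\end{equation}

\emph{1. Normal ordering.} In the plane, $b(z)^*b(z)b(w)^*b(w)=(M_2+M_3+M_4)(z,w)$, where
\begin{gather*}
M_2=\langle\beta_z,\beta_w\rangle\,b(z)^*b(w),\qquad M_4=b(z)^*b(w)^*b(w)b(z),\\
M_3=\sum_{i,j\in\{0,1\}}\pm\langle U_ze_i,U_we_j\rangle\,b(z)^*c_{1-j}(w)^*c_{1-i}(z)b(w).
\end{gather*}
Each contraction $\langle U_ze_i,U_we_j\rangle$ is $e^{i\operatorname{Im}\bar zw}e^{-|w-z|^2/2}$ times a polynomial in $w-z$ and its conjugate, and $\langle\beta_z,\beta_w\rangle$ is the determinant of these contractions. Put
\[
X_k=\int_{\bC/\Omega}\int\hat M_k(z,z+w)\,d\mu(w)\,d\mu(z).
\]
Here $w$ ranges over $\bC$ for $k=2,3$, and over the centered fundamental domain $\mathcal R$ of $\Omega$ for $k=4$. Then $X_4\geq0$, and $X_3=O(1)\hat H$ by \eqref{eq:CS}. The reproducing formula $\int\beta_w\langle\beta_w,\beta_z\rangle\,d\mu(w)=\beta_z$, which converges in Schwartz space, gives $X_2=\hat H$.

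Normal ordering of $\hat H^2$ produces the same three expressions, with $w\in\mathcal R$ and with the contractions \eqref{eq:Poisson}. The terms with $\omega\neq0$, and the parts of $X_2$ and $X_3$ with $w\notin\mathcal R$, are Gaussian tails. By \eqref{eq:CS},
\begin{equation}\label{eq:square}
\hat H^2=\hat H+X_3+X_4+o_D(1)\hat H .
\end{equation}

\emph{2. A planar inequality.} Let $\zeta\geq0$ be a smooth function on $[0,1]$ that vanishes near $0$. Put $I_1=\int_0^1\zeta u\,du$ and $I_k=\int_0^1\zeta^2u^{k-1}du$ for $k=2,3,4$. By \eqref{eq:cond}, taking $\zeta$ close in $L^2$ to $1/(1-(1-\gamma')u)$, we can arrange that
\begin{equation}\label{eq:zeta}
2I_1-I_2+(1-\gamma')I_3>\frac1{2\gamma}.
\end{equation}
We fix such a $\zeta$. For $0<\eps<1/4$ let
\[
t=\sqrt{1-\eps},\qquad u(z)=e^{-\eps|z|^2},\qquad A=\int\zeta(u(z))\,b(z)^*b(z)\,d\mu(z).
\]
The self-adjoint operator $A$ vanishes on $\ker H^{\rm pl}$. On the orthogonal complement, $2A-A^2\leq1\leq H^{\rm pl}/\gamma$. Hence
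\begin{equation}\label{eq:Y}
Y:=A^2-2A+H^{\rm pl}/\gamma\geq0 .
\end{equation}

\emph{3. Passing to the surface.} Let $T$ be a contraction from $L^2(\bR)$ to the one-particle space of the surface. Replacing $c(f)$ by $c(Tf)$ in the normal-ordered form of $Y$ preserves positivity. Indeed, the result is $\Gamma(v)^*(Y\otimes1)\Gamma(v)$ for the isometry $v=\big(T^*,(1-TT^*)^{1/2}\big)$.

We take $T=\rho\,\Pi U_at^{\mathbf n}$ with $a\in\bC$. The Hilbert--Schmidt norm satisfies
\[
\|t^{\mathbf n}U_\omega t^{\mathbf n}\|_2^2=(1-t^4)^{-1}e^{-|\omega|^2(1-t^2)/(1+t^2)} .
\]
By \eqref{eq:Poisson}, $T$ is therefore a contraction for some $\rho=1-o_D(1)\leq1$ that does not depend on $a$. The coherent states satisfy
\[
t^{\mathbf n}U_ze_0=\sqrt{u(z)}\,U_{tz}e_0,\qquad t^{\mathbf n}U_ze_1=\sqrt{u(z)}\,U_{tz}(te_1-\eps\bar ze_0).
\]
So $b(z)$ is replaced exactly by $\rho^2t\,u(z)\,\hat b(a+tz)$, up to the phase in $U_aU_{tz}$. These phases cancel when the coefficients of $M_k$ are translated by $a$ as well. In particular, $M_4(z,w)$ becomes $\rho^8t^4u(z)^2u(w)^2\hat M_4(a+tz,a+tw)$.

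On the support of $\zeta\circ u$ we have $\eps|z|\leq C\sqrt\eps$, and hence $\eps|\operatorname{Im}\bar zw|\leq C\sqrt\eps\,|w-z|$. For $z,w$ in this support and $k=2,3$, the operator $M_k(z,w)$ therefore becomes
\[
\rho^{2k}\big(u(z)u(w)\big)^{k/2}\Big[\hat M_k(a+tz,a+tw)+\hat b(a+tz)^*E\,\hat b(a+tw)\Big],\qquad \|E\|\leq C\sqrt\eps\,e^{-|z-w|^2/4}.
\]

\emph{4. Averaging.} Integrate the resulting inequality over $a\in\bC/\Omega$ against $\frac\eps2\,d\mu(a)$. We use that
\[
\frac\eps2\int_\bC f(u(z))\,d\mu(z)=\int_0^1f(u)\,\frac{du}u .
\]
The last two terms of \eqref{eq:Y} give $\rho^4t^2\big(\frac1{2\gamma}-2I_1\big)\hat H$. The terms containing $E$ give $O(\sqrt\eps)\hat H$, by \eqref{eq:CS}. With $\zeta_k=(\zeta\circ u)\,u^{k/2}$, the main term coming from $M_k$ is
\[
\int_{\bC/\Omega}\int_\bC R_k(w/t)\,\hat M_k(z,z+w)\,d\mu(w)\,d\mu(z),\qquad R_k(w)=\frac\eps2\int\zeta_k(z)\zeta_k(z+w)\,d\mu(z),
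\]
multiplied by $\rho^{2k}t^{-2}$ for $k=2,3$ and by $\rho^8t^2\leq1$ for $k=4$.

Each $\zeta_k$ is a fixed smooth, compactly supported function of $\sqrt\eps z$. Thus $0\leq R_k\leq R_k(0)=I_k$ and $|R_k(w)-I_k|\leq C\sqrt\eps\,|w|$. For $k=2,3$ the main term is therefore $I_kX_k+(O(\sqrt\eps)+o_D(1))\hat H$. For large $D$, the support of $R_4(\cdot/t)$ lies in $\mathcal R$. Since $\hat M_4\geq0$, the term with $k=4$ is then at most $I_4X_4\leq I_3X_4$. Altogether,
\[
I_3(X_3+X_4)+\Big(I_2-2I_1+\frac1{2\gamma}+C\sqrt\eps+o_D(1)\Big)\hat H\geq0 .
\]
By \eqref{eq:square}, this gives
\[
I_3\hat H^2\geq\Big(2I_1-I_2+I_3-\frac1{2\gamma}-C\sqrt\eps-o_D(1)\Big)\hat H .
\]
Choose first $\eps$ small and then $D$ large. By \eqref{eq:zeta}, the coefficient on the right exceeds $\gamma'I_3$.
\end{proof}

\section{The truncated model}\label{sec:trunc}

We use the spin representation and the following facts from \cite[Section~2]{NWY}, in particular Corollary~2.4, the proof of Lemma~2.8, and Theorem~2.15 there. Let $C_J$ project onto the span of the void-monomer-dimer tiling configurations of an interval $J$, and let $G_J$ project onto $\ker H_J^{\rm tr}$.
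\begin{itemize}
\item If $|J|\geq8$, then $G_J\leq C_J$. If $|J\cap J'|\geq6$, then $C_JC_{J'}=C_{J\cup J'}$.
\item The tilings split into classes labeled by root tilings. Call $x$ a \emph{bond} of a class if its root tiling has monomers starting at $x$ and at $x+3$. The tilings in the class correspond to the sets $\mathsf D$ of bonds no two of which share a monomer.
\item Each class spans a subspace that is invariant under all terms of the Hamiltonian. On it the only nonzero terms are the $Q_x^*Q_x$ with $x$ a bond. The equation $Q_x\psi=0$ says that $\psi(\mathsf D\cup\{x\})=\lambda\psi(\mathsf D)$ whenever $x$ can be added to $\mathsf D$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:trunc}]
The projections $G_J$ satisfy \eqref{eq:local}. Let $J=[a,b']$ and $J'=[b,c]$, with $a\leq b\leq b'\leq c$, overlap in at least $M\geq8$ sites. By the facts above, $G_JG_{J'}-G_{J\cup J'}$ vanishes on the orthogonal complement of $\ran C_{J\cup J'}$ and preserves each class of $J\cup J'$.

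Fix a class, and write $\psi(\mathsf D)=\lambda^{|\mathsf D|}f(\mathsf D)$. Up to normalization, this identifies its span with the $L^2$-space of the probability measure proportional to $|\lambda|^{2|\mathsf D|}$. The projection $G_J$ becomes the conditional expectation given the bonds $x>b'-3$. Likewise, $G_{J'}$ conditions on the bonds $x<b$, and $G_{J\cup J'}$ is the expectation. So $\|G_JG_{J'}-G_{J\cup J'}\|$ on this class is the maximal correlation between the two groups of bonds.

The occupation variables of the bonds, read from left to right, form a two-state Markov chain. The maximal correlation is therefore the product of the moduli of the correlation coefficients of consecutive bonds between the two groups. Consecutive bonds that share no monomer are independent. For two bonds that share one, let $p_0,p_1,p_2$ be the probabilities of the occupations $00,10,01$. Removing a dimer shows that $p_1,p_2\leq|\lambda|^2p_0$. The modulus of the correlation coefficient is thus
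\[
\Big(\frac{p_1p_2}{(p_0+p_1)(p_0+p_2)}\Big)^{1/2}\leq\frac{|\lambda|^2}{1+|\lambda|^2}\leq e^{-1/(1+|\lambda|^2)} .
\]
Unless the product vanishes, it has at least $(M-2)/3\geq\frac53(1+|\lambda|^2)$ factors. It is then at most $e^{-5/3}<1/4$, so part~2 of Lemma~\ref{lem:crit} applies.

Let $\gamma$ be the minimum in the theorem. For $|\Lambda|<2M$ there is nothing to prove. Otherwise divide $\Lambda$ into at least two segments with between $M$ and $2M$ sites. Every term of the Hamiltonian lies in at most two of the intervals $A_l$. Hence
\[
1-G_\Lambda\leq2\sum_l(1-G_{A_l})\leq\frac2\gamma\sum_lH_{A_l}^{\rm tr}\leq\frac4\gamma H_\Lambda^{\rm tr}. \qedhere
\]
\end{proof}

\end{document}
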